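\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\Y}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\bC}{\mathbf C}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\drop}{drop}

\begin{document}

\title{Milnor formula and characteristic cycles\\ in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

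\begin{abstract}
For a constructible complex on a scheme of mixed characteristic, we define the Milnor number of a function by deforming its Kummer coverings over Witt vectors. We prove that it is the intersection number of the FW-differential of the function with a cycle supported on the singular support. The cycle is effective for a perverse sheaf.

On a projective scheme, this cycle and an explicit term coming from the generic fiber compute the conductor of every constructible complex.
\end{abstract}

Let $K$ be a complete discrete valuation field of characteristic $0$ with algebraically closed residue field $k$ of characteristic $p>0$, and put $S=\Spec\OO_K$. Let $X$ be a regular scheme of dimension $n$, of finite type over $S$. Let $\F$ be a constructible complex on $X$ with coefficients in a finite field $\Lambda$ of characteristic $\ell\ne p$.

Saito \cite{S2} introduced the FW-cotangent bundle $FT^*X$. It has rank $n$ over the closed fiber $X_k$, and every function $g$ gives a section $w(g)$ of it. He defined the singular support $SS\F\subset FT^*X$ and determined it for some Kummer coverings. Ooe and Takeuchi \cite{OT} have since proved that $SS\F$ always exists and has dimension at most $n$. This article supplies the multiplicities. It proves analogues of the Milnor formula and of the index formula of \cite{S1}, with no condition on $\F$.

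Over a field, the multiplicities are read off from the vanishing cycles of functions. In mixed characteristic, the local acyclicity of morphisms out of $X$ does not even detect the singular support \cite[Remark 3.1.6]{S2}. We use functions in another way. For a unit $g$, the pull-back to the covering $u^{p^N}=g$ kills the line spanned by $w(g)$. We deform this covering by replacing $u^p$ with $u^p+[\varpi]u$, where $[\varpi]$ is the Teichm\"uller lift of a parameter of characteristic $p$. The vanishing cycles of the deformation give a rational number $\mu_N(\F,g,x)$ at a point $x$ (Definition \ref{dfmu}).

The main result, Theorem \ref{thmM}, gives a unique $n$-cycle $CC\F$ with rational coefficients, supported on $SS\F$, such that
\[
\mu_N(\F,g,x)=(CC\F,w(g))_x\qquad\text{for all large }N.
\]
For $X$ smooth over $S$, the formula holds whenever $w(g)$ meets an explicit cone $C$ of dimension $\le n$ in an isolated point, lying outside a cone $H$ of dimension $<n$. A regular $X$ is treated by embedding it. The cycle is effective if $\F$ is perverse, and it recovers the cycle of \cite{S1} if $\F$ is supported on the closed fiber of a smooth $X$ (Proposition \ref{preff}).

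Ramification along horizontal subschemes contributes to the conductor through a second cycle. The Liouville form vanishes on the characteristic cycle of $\F_K=\F|_{X_K}$, so it is torsion on an integral model. Its order of torsion defines a cycle $\Delta\F$ (Definition \ref{dfD}). For a closed immersion $i\colon X\to\bP=\bP^d_S$, Theorem \ref{thmC} states that
\[
\chi(X_{\bar K},\F)+\Sw R\Gamma(X_{\bar K},\F)-\chi(X_k,\F)
=(\Delta i_*\F,0)_{T^*\bP_k}-(CC\F,0)_{FT^*X}.
\]

The closest earlier work is that of Ooe \cite{Oo}. He defines a cycle on $FT^*X$ for a sheaf of rank one on an arithmetic surface, by explicit formulas, and proves a conductor formula for it. Conductor formulas in terms of $0$-cycle classes go back to Bloch \cite{Bl} and to Kato and Saito \cite{KS1}, \cite{KS2}. We do not use them.

Several ideas are borrowed. The passage from a conservation law to a cycle follows Deligne and Saito \cite{S1}. Our coverings replace the kernel of Laumon's Fourier transform \cite{La}, and Section \ref{ssSP} is close in spirit to Ramero's $p$-adic stationary phase \cite{Ra}. Proposition \ref{prGOS} is an analogue of the formula of Deligne and Laumon for the jump of the Swan conductor. We obtain it by tilting from Huber's trace formula \cite{H3}.

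Two properties known over a field are not proved here: the integrality of the coefficients, here to be expected only up to powers of $p$, and the occurrence in $CC\F$ of every $n$-dimensional component of $SS\F$ when $\F$ is perverse.

\tableofcontents

\section{Vanishing cycles over Witt vectors}

This section sets up vanishing cycles for families of $S$-schemes with a parameter of characteristic $p$. Section \ref{ssV} shows that transversality makes them vanish. Section \ref{ssAn} describes them analytically, and Section \ref{ssE} relates them to conductors.

Let $\pi$ be a uniformizer of $K$. We normalize $\ord\pi=1$ and put $e=\ord p$. The alternating sum of dimensions is written $\chi$. For a constructible complex on a henselian trait with perfect residue field, put
\[
a=\chi(\text{generic stalk})+\Sw(\text{generic stalk})-\chi(\text{closed stalk}).
\]
For $X$ proper over $S$, we write $a(X,\F)$ for this invariant of the direct image.

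We use the following notions from \cite{S2}. The FW-differential satisfies
\[
w(ab)=b^pw(a)+a^pw(b),\qquad w(a+b)=w(a)+w(b)-P(a,b)w(p),
\]
where $pP(a,b)=(a+b)^p-a^p-b^p$. Let $C\subset FT^*X$ be a closed conical subset, or cone for short. A separated morphism $h\colon Y\to X$ of finite type of regular schemes is $C$-transversal if the kernel of $h^*FT^*X\to FT^*Y$ meets $h^*C$ only in $0$. It is $\F$-transversal if $h^*\F\otimes Rh^!\Lambda\to Rh^!\F$ is an isomorphism. The complex $\F$ is micro-supported on $C$ if $C$ contains the $0$-section over its support and every $C$-transversal $h$ is $\F$-transversal near $Y_k$. By \cite[Theorems A and B]{OT}, there is a smallest such cone $SS\F$, and $\dim SS\F\le n$.

\subsection{Vanishing cycles and transversality}\label{ssV}

For a perfect $k$-algebra $R$, let $W(R)$ denote the ring of Witt vectors with scalars extended to $\OO_K$. Let $\bC$ be the completed algebraic closure of $k((\varpi))$ and $V$ its valuation ring. Put $A=W(V)$. This ring maps to the two discrete valuation rings $\OO_K=W(k)$ and $W(\bC)$.

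\begin{df}
Let $Y$ be a scheme of finite presentation over $A$, and let $i\colon Y_k\to Y$ be the closed fiber, whose underlying set is defined by $\pi=[\varpi]=0$. For a complex $\G$ on $Y$, put $\Phi(\G)=Ri^!\G[1]$.
\end{df}

The functor $\Phi$ commutes with proper direct images and \'etale pull-backs.

\begin{pr}\label{prT}
Let $\F$ be micro-supported on $C$. Let $B$ be smooth over $S$, let $Y\to B$ be flat of finite type and let $Y\to X$ be an $S$-morphism. Let $\beta\in B(A)$ have image $b\in B(\OO_K)$. Then $\Phi(\F|_{Y_\beta})$ vanishes at the points where $Y_b$ is regular and $Y_b\to X$ is $C$-transversal.
\end{pr}

\begin{proof}
Let $y$ be a geometric point of this kind. Consider rings $R\to A$ through which $\beta$ factors, together with an element $\varpi\in R/\pi$ above $\varpi$. Let $H(R)$ be the stalk, at the image of $y$, of the local cohomology of $\F|_{Y_R}$ along $\pi=\varpi=0$. The functor $H$ commutes with filtered colimits. By formal gluing \cite[Theorem 6.4]{BM}, it is unchanged by a map inducing isomorphisms modulo all powers of $\pi$. So a given class in $H(A)$ comes from $W(V_0)$ for a countably generated perfect subalgebra $V_0\subset V$.

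It suffices to construct smooth $\OO_K$-algebras $R'_0\to R_1\to R'_1\to R_2\to\cdots$ mapping to $A$ with two properties: $\varinjlim R_j/\pi$ is a perfect subalgebra of $V$ containing $V_0$, and each $H(R_j)\to H(R'_j)$ is zero.

Let $\Spec R'_0$ be an affine neighborhood of $b$. Suppose that $R'_{j-1}$ is given. Choose a smooth $k$-algebra $V_j\subset V$ containing $\varpi$, the $p$-th roots of the image of $R'_{j-1}$ and the first $j$ generators of $V_0$. By \cite[Theorem 4.1]{dJ}, we can take $V_j$ with \'etale coordinates $t_a$ in which $\varpi$ is a unit times a monomial. Lift $V_j$ to an \'etale $\OO_K[t_a]$-algebra $\tilde V_j$, and map it to $A$ by $t_a\mapsto[t_a]$. Let $R_j$ be obtained from $R'_{j-1}\otimes\tilde V_j$ by adjoining $I/\pi$, where $I$ is the kernel of the map to $V_j$. This dilatation is smooth over $\tilde V_j$ and maps to $A$. The map $R'_{j-1}/\pi\to R_j/\pi$ factors through $V_j$, which gives the first property.

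Let $Z$ be the divisor on $Y_{R_j}$ defined by the monomial. The section $R_j\to A\to\OO_K$ lies on each divisor $t_a=0$ that passes through the image of $y$. Hence $Y_{R_j}$ and all strata of $Z$ are regular and $C$-transversal near that image. By \cite[Lemma 1.1.7, Proposition 1.1.8.1]{S2}, we have there
\begin{equation}\label{eqZ}
\F\otimes R\Gamma_Z\Lambda\xrightarrow{\ \sim\ }R\Gamma_Z\F .
\end{equation}
By purity, adjoining $\ell$-th roots of the $t_a$ induces zero on the cohomology sheaves of $R\Gamma_Z\Lambda$. Now $H(R_j)$ is obtained from (\ref{eqZ}) by taking local cohomology along $\pi=0$. So $R'_j=R_j[t_a^{1/\ell^s}]$ has the second property for large $s$.
\end{proof}

\subsection{Analytic fibers}\label{ssAn}

We use the \'etale cohomology of diamonds \cite{Sc}. For an $S$-scheme $X$, let $X^\diamond$ be the v-sheaf of its $\pi$-adic completion and $X^{\an}$ the rigid generic fiber of this completion. For an $A$-scheme $Y$, let $Y^{\an}$ be the analytic locus of its $(\pi,[\varpi])$-adic completion.

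On analytic spaces, \emph{constructible} means perfect-constructible in the sense of \cite[\S20]{Sc}, so the strata are Boolean combinations of quasi-compact open subsets. A complex is \emph{overconvergent} if its stalk at each point equals its stalk at the generalization of rank one. Pull-backs from schemes are overconvergent. We write ULA for universally locally acyclic. We need the following known facts.

\begin{lm}\label{lmfacts}
{\rm 1.} The ULA complexes are stable under base change, \'etale pull-back, proper direct image, cones and summands. The sheaf $\Lambda$ is ULA for a cohomologically smooth morphism. If $\G$ is ULA for a quasi-compact separated $f$, then $Rf_!\G$ is constructible and $Rf_*\G$ is the dual of a constructible complex. A ULA complex for a morphism of $K$-varieties remains ULA on the analytifications.

{\rm 2.} Overconvergence is preserved by $Rf_*$ for quasi-compact separated $f$, and by $Rf_!$ for partially proper $f$. These functors commute with base change. A constructible overconvergent complex is locally constant.

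{\rm 3.} Constructible complexes and their morphisms descend through cofiltered limits of spatial diamonds. On a rigid space, a constructible complex and its dual are locally constant near each classical point, and vanish if their stalks at the classical points vanish.

{\rm 4.} Let $Y$ be separated of finite presentation over $A$, and let $q\colon Y^{\an}\to\bar\Y=(\Spec A)^{\an}$ be the projection. For a constructible complex $\G$ on $Y$, the cone of $R\Gamma(Y_k,\G)\to R\Gamma(\bar\Y,Rq_*\G)$ is $R\Gamma(Y_k,\Phi\G)$. The same holds with $R\Gamma_c(Y_k,-)$ and $Rq_!$.
\end{lm}

For 1--3, see \cite[\S\S17--22]{Sc} and \cite[\S IV.2]{FS}. The last assertion of 1 holds because both notions of ULA are dualizability \cite{LZ}, \cite[Theorem IV.2.23]{FS}. Assertion 4 is \cite[3.5.11, 3.5.13]{H1} over a noetherian ring, and it passes to the limit by \cite[Proposition 14.9]{Sc}.

\begin{lm}\label{lmULA}
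Let $X$ be separated of finite type over $S$, and let $D$ be a perfectoid space over $k$. Every constructible complex on $X$ is ULA for $X^\diamond\times D\to D$.
\end{lm}

\begin{proof}
A locally constant sheaf becomes unipotent on a covering of degree prime to $\ell$. By Gabber's alterations of degree prime to $\ell$ \cite[X, Theorems 2.1, 2.4]{ILO} and induction on the support, the proper direct images of $\Lambda$ from regular schemes generate all constructible complexes under cones and summands. So we may assume that $X$ is regular and that the complex is $\Lambda$.

Near a closed point of $X_k$, regular parameters $x_1,\dots,x_n$ embed $X$ as a divisor $f=0$ in an \'etale $\bA^n_S$-scheme $P$, with $w(f)$ outside the span of the $w(x_i)$. Let $\tilde X\to X^\diamond$ be the proper covering that classifies compatible $p$-power roots of the $x_i$. A point of $\tilde X$ with values in $(R,R^+)$ is a point $x\in P_k(R^+)$ together with an untilt killing $f([x])\in W(R^+)$. The coefficient of $\pi$ in $f([x])$ is a unit. So the untilt exists if and only if $f(x)$ is topologically nilpotent, and it is then unique.

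Thus $\tilde X$ is open in $P_k^\diamond$, and $\tilde X\times D\to D$ is cohomologically smooth. The normalized traces make $\Lambda$ a summand of the direct image of $\Lambda$ from $\tilde X$.
\end{proof}

\subsection{Euler characteristics}\label{ssE}

For a perfectoid space $D$ over $\bC$, put $\Y_D=S^\diamond\times D$, and write $\Y$ when $D$ is a point. Define $\theta$ by $|[\varpi]|=|p|^\theta$. For an interval $I$, let $\Y_I$ be the part where $\theta\in I$. The space $\bar\Y$ is the union of $\Y$ and a point $\theta=\infty$ with residue field $K$. The point $\theta=0$ is defined by $\pi=0$.

The \emph{classical points} of $\Y_{(0,\infty)}$ are the zeros of the elements $\pi-[b]$. Their residue fields are algebraically closed of characteristic $0$. If $f\in A$ has nonzero image in $\OO_K$, the theory of Newton polygons \cite[Chapter 2]{FF} gives
\begin{equation}\label{eqzeros}
\sum_{z\text{ classical}}\ord_zf=\ord_{\OO_K}f-\ord_{W(\bC)}f .
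\end{equation}

Let $K_\infty=\bigcup K_m$ be the cyclotomic $\mathbf Z_p$-extension of $K$, with group $\Gamma$ and field of norms $k((T))$. Base change to $K_\infty$ defines a $\Gamma$-torsor over $\Y_{(0,\infty)}$. By tilting, the torsor is the perfection of the rigid curve $0<|T|<1$, and we identify their \'etale sites.

Let $L$ be a locally constant sheaf near the circle with parameter $\theta\in\mathbf Q_{>0}$. Its frame bundle is a torsor under $G=GL_{\rk L}(\Lambda)$. The pull-back of the frame bundle to the rigid curve carries a free action of $G\times\Gamma$. We call $\theta$ \emph{standard} if, over an annulus around the circle, this pull-back is a disjoint union of annuli. By semistable reduction, the standard $\theta$ are dense.

Choose coordinates $x$ on these annuli with $|x|$ increasing with $|T|$. For $\sigma\in G$ different from $1$, put
\[
s(\sigma)=\int_\Gamma\sum\deg\Bigl(\frac{(\sigma,\gamma)^*x}{x}-1\Bigr)d\gamma .
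\]
The sum runs over the annuli stable under $(\sigma,\gamma)$, and $\Gamma$ has volume $1$. The function in parentheses is invertible because the action is free, and $\deg$ is the exponent of its dominant monomial. The integrand is locally constant. Define
\[
\tau_\theta(L)=\frac1{|G|}\sum_{\sigma}s(\sigma)\bigl(\rk L-{\rm Br}(\sigma)\bigr),
\]
where $\sigma\neq1$ runs over the elements of order prime to $\ell$ and ${\rm Br}$ is the Brauer character. For a complex, take the alternating sum over the cohomology sheaves.

A sheaf is \emph{Kummer} at a classical point $z$ if, on a punctured neighborhood, it is trivialized by a root of a local equation of $z$. For a complex with such cohomology sheaves, $\drop_z$ is the generic value of $\chi$ minus its value at $z$.

\begin{pr}\label{prGOS}
{\rm 1.} Over any complete algebraically closed extension of $\bC$, let $M$ be locally constant near $\Y_{[\theta,\theta']}$, with $\theta,\theta'$ standard. Then $\chi_c(\Y_{(\theta,\theta']},M)=\tau_{\theta'}(M)-\tau_\theta(M)$.

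{\rm 2.} Let $M$ be a bounded complex with finite stalks near $\bar\Y_{[\theta,\infty]}$, with $\theta$ standard. Assume that it is locally constant outside finitely many classical points and Kummer at these. Then $R\Gamma_c(\Y_{(\theta,\infty)},M)$ is finite and
\[
\chi_c(\Y_{(\theta,\infty)},M)=\Sw M_\infty-\tau_\theta(M)-\sum_z\drop_zM .
\]

{\rm 3.} Let $\G$ be a constructible complex on $\Spec A$. Assume that it is locally constant on $\Spec A[1/\pi f]$ for some $f$ with nonzero image in $\OO_K$. Then $\Phi(\G)$ is finite and
\[
\chi\,\Phi(\G)=a(\G|_{\OO_K})-a(\G|_{W(\bC)})-\sum_z\drop_z\G .
\]
\end{pr}

\begin{proof}
It is enough to treat a sheaf $L$.

1. Huber's trace formula \cite[Theorem 6.3]{H3} applies to an automorphism $\phi$ without fixed points of a smooth affinoid curve. It says that the trace of $\phi$ on $R\Gamma_c(\mathbf Q_\ell)$ is a sum of local terms at the boundary points fixed by $\phi$. The term is $\deg(\phi^*x/x-1)$, for a coordinate $x$ decreasing towards the boundary point.

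Let $\Omega\subset\Y_{(0,\infty)}$ be an open subset whose inverse image in the rigid curve is an affinoid, and let $\Omega'$ be the frame bundle over it. Since $\Gamma$ is a pro-$p$ group, the trace of $\sigma$ on $R\Gamma_c(\Omega',\mathbf Q_\ell)$ is the average of the traces of the $(\sigma,\gamma)$ on the pull-back. As $R\Gamma_c(\Omega',\mathbf Z_\ell)$ is perfect over $\mathbf Z_\ell[G]$, we have
\begin{equation}\label{eqBr}
\chi_c(\Omega,L)-\rk L\cdot\chi_c(\Omega,\Lambda)
=\frac1{|G|}\sum_{\sigma}{\rm Tr}(\sigma)\bigl({\rm Br}(\sigma)-\rk L\bigr).
\end{equation}
The right side is thus a sum of boundary terms. For an annulus, $\chi_c(\Omega,\Lambda)=0$, the inner boundary contributes $-\tau$ and the outer one contributes $\tau$. This gives 1.

2 and 3. We compute the terms at $\infty$, at $0$ and at the singular points in turn.

Near $\infty$, the sheaf comes from a Galois extension $K'/K$, and we may replace $G$ with its group. The pull-back is a union of $[K'\cap K_\infty:K]$ annuli. Their coordinate $x$ is a uniformizer of the field of norms of $K'K_\infty$. Hence $s(\sigma)+1$ is the average of $\ord_x(\tilde\sigma x-x)$ over the lifts $\tilde\sigma\in{\rm Gal}(K'K_\infty/K)$ of $\sigma$. These lifts form a compact set not containing $1$. So, for large $m$, the orders can all be computed with a uniformizer of $K'K_m$ \cite[\S3.3]{Wi}. Their average is then $i_G(\sigma)$ by \cite[IV, Proposition 3]{Se}. Therefore $\tau_\theta(L)=\Sw L_\infty$ for all large $\theta$.

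For the term at $0$ in 3, we may assume that $\pi$ does not divide $f$. Give $A$ the $\pi$-adic topology. For small $b\in V$, the element $f$ is invertible on the rational subset $|\pi|\le|[b]|$ of ${\rm Spa}(A[1/\pi],A)$. After base change to $K_\infty$, this subset is perfectoid. Its tilt is the completed perfection of $V((T))\langle T/b\rangle$, and the frame bundle descends to that ring.

So our covering of a small punctured disc extends to a finite covering of the disc. Its completion at $T=0$ is given by the field of norms of the extension of $W(\bC)[1/\pi]$ defined by $L$. On a smaller disc, the covering is a union of discs. There $(\sigma,\gamma)^*x-x$ vanishes only at $x=0$, so its degree is its order at $0$. The preceding computation shows that $\tau_\theta(L)$ is the Swan conductor over $W(\bC)[1/\pi]$ for all small $\theta$.

Around each singular point $z$, remove the image $B_z$ of a small $\Gamma$-stable finite union of open discs. We have $\chi\,R\Gamma(K,-)=0$. So (\ref{eqBr}) and Lemma \ref{lmfacts}.4 give 2 and 3 up to one error term for each $z$. This term is the sum of the boundary term of $B_z$ and of
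\[
\chi_c(B_z-\{z\},L)-\rk L\cdot\chi_c(B_z-\{z\},\Lambda).
\]
It depends only on $L$ near $z$, up to constant summands, and the same is true of the finiteness. It therefore suffices to prove 3 for one sheaf that has the given monodromy at $z$ and no other singular point.

The monodromy is a representation of some $\mu_m$. Formula 3 is compatible with direct image from a finite extension of $K$, so assume $\mu_m\subset K$. Let $\pi-[b]$ define $z$, and use the covering $s^m=\pi-[b]$ of $\Spec A$. By additivity, and after enlarging $\Lambda$, we may assume that $m$ is prime to $\ell$ and that $L$ is the summand of the direct image of $\Lambda$ attached to a character $\psi\ne1$.

The ring $\OO_K[\pi^{1/m}]$ is regular, so $\Phi(L)=0$ by Proposition \ref{prT}. The covering is normal over $\OO_K$ and over $W(\bC)$, with discriminants of orders $m\ord m+m-1$ and $m\ord m$. The conductors of $\psi$ depend only on its order. By the conductor-discriminant formula and induction on $m$, we get $a(L|_{\OO_K})-a(L|_{W(\bC)})=1=\drop_zL$.
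\end{proof}

\section{Kummer coverings}

This section introduces the sheaves used as test objects. Their conductors are computed in Section \ref{ssK}. Sections \ref{ssSP} and \ref{ssL} show that, after twisting by them, conductors depend only on the characteristic cycle of the generic fiber.

\subsection{Conductors}\label{ssK}

Put $Q(u)=u^p+\varepsilon u$. Let $Q^N$ be its $N$-th iterate, a finite flat endomorphism of $\bP^1$ over $\Spec\OO_K[\varepsilon]$. For $N\ge2$, define
\[
\K_N={\rm Coker}(Q^{N-1}_*\Lambda\to Q^N_*\Lambda),\qquad
r_N=(p-1)p^{N-1},\qquad \kappa_N=eN+\frac e{p-1}.
\]
The sheaf $\K_N$ is a summand of $Q^N_*\Lambda$ of generic rank $r_N$. It vanishes where $\pi=\varepsilon=0$, and $\K_{N+1}=Q_*\K_N$. We write $\K_N(y,\varepsilon)$ for its stalks. Over $A$, we always put $\varepsilon=[\varpi]$.

Let $\OO$ be the ring of integers of a complete algebraically closed extension of $K$. Let $\xi=\pi-[\pi^\flat]$ generate the kernel of $W(\OO^\flat)\to\OO$. The field $\bar K$ lifts uniquely to $W(\OO^\flat)[1/p]/\xi^2$. For $y\in\OO_{\bar K}$, define $\eta(y)\in\OO[1/p]$ by
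\[
y=[y^\flat]+\eta(y)\xi .
\]
It is well defined modulo the maximal ideal. If $|\eta(y)|\ge1$, we put $\delta(y)=-\ord\eta(y)$, and we express this condition by writing $\delta(y)\ge0$.

Modulo $\OO$, the map $\eta$ is a derivation. Let $\pi'$ be a uniformizer of a finite extension, with Eisenstein polynomial $E$. Then $E([\pi'^\flat])$ generates $(\xi)$, so $|\eta(\pi')|=|E'(\pi')|^{-1}$. Thus, as in \cite{Fo}, $\eta$ embeds $\Omega^1_{\OO_{\bar K}/\OO_K}$ in $\OO[1/p]/\OO$, and $\delta(y)$ is the order of the annihilator of $dy$.

\begin{lm}\label{lmK}
Let $y\in\OO_{\bar K}^\times$ satisfy $\delta(y)\ge0$, and let $O$ be the set of its conjugates.

{\rm 1.} For large $N$, the representation $\bigoplus_{y'\in O}\K_N(y',0)$ of $G_K$ satisfies
\[
\dim+\Sw=|O|\,r_N(\kappa_N+\delta(y)).
\]
For a fixed $s$ and large $N$, it has no invariants under the ramification group $G_K^s$.

{\rm 2.} Summing over the classical points $z$, we have
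\[
\sum_z\sum_{y'\in O}\bigl(r_N-\dim\K_N(y',[\varpi](z))\bigr)=|O|\,r_N\kappa_N .
\]
\end{lm}

\begin{proof}
1. Let $(y_j)$ be a compatible system of $p^j$-th roots of $y$. Let $\pi_j$ be a uniformizer of $K(y_j)$ and $\mathfrak d_j$ the order of its different over $K$. We have $\delta(y_j)=\delta(y)+je$. So for $j\ge1$,
\[
\mathfrak d_j=\delta(y)+je+d_j,\qquad d_j=\ord(dy_j/d\pi_j)\ge0 .
\]
Write $y_j=b^p(1+x)$ in $K(y_j)$, with one of the following two possibilities. Either $x=0$, and we put $d'=pe/(p-1)$. Or $0<\ord x<pe/(p-1)$ and $\ord x/\ord\pi_j$ is prime to $p$, and we put $d'=\ord(x/\pi_j)$.

The formula for the different of a Kummer extension of degree $p$ gives $\mathfrak d_{j+1}-\mathfrak d_j=e-(p-1)d'/p$. That is, $d_{j+1}=d_j-(p-1)d'/p$. Differentiating $y_j=b^p(1+x)$ gives $\min(d_j,e)=\min(d',e)$. Hence $d_j<e$ after a bounded number of steps. From then on, each step has degree $p$ and $d_{j+1}=d_j/p$.

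So the sum of $d_j$ over all $p^j$-th roots of elements of $O$ is eventually constant, and so is the number of their orbits. By the conductor-discriminant formula,
\[
\dim+\Sw=|O|\bigl(p^N(\delta(y)+Ne)-p^{N-1}(\delta(y)+(N-1)e)\bigr),
\]
which is the stated value.

Since $\delta(y)\ge0$, no power of $y$ is a Teichm\"uller lift. So the Galois group of $K(\mu_{p^\infty},y^{1/p^\infty})$ over $K(y)$ contains an open subgroup of $\mathbf Z_p(1)$. The ramification groups of this $p$-adic Lie group are open \cite{Sen}. For large $N$, some element of $G_K^s$ therefore multiplies all $p^N$-th roots of $y$ by a primitive $p$-th root of unity. This element has no invariants in $\K_N(y,0)$.

2. We claim that the covering $Q^j(u)=y$ is regular above each $z$. Let $u$ be a multiple root at $z$. It is a singular point only if $y\equiv Q^j([u^\flat])$ modulo $\xi^2$. In that case $\eta(y)$ is the value of $(Q^j([u^\flat])-[y^\flat])/\xi\in A$. The image of this element in $\OO_K$ is zero, which contradicts $\delta(y)\ge0$.

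Hence $p^j$ minus the number of points above $z$ is the order at $z$ of the discriminant. The discriminant is a unit over $W(\bC)$ and has order $p^jje$ at $\varepsilon=0$. Apply (\ref{eqzeros}) to its norm, for $j=N$ and $j=N-1$, and subtract.
\end{proof}

\subsection{Stationary phase}\label{ssSP}

\begin{lm}\label{lmvan}
Let $T$ be a quasi-compact separated rigid space over $K$ with a function $\varepsilon$ such that $|\varepsilon|^2\le|p|$. Let $\Omega\subset\bP^{1,\an}$ be a quasi-compact open subset. Assume that $\Omega\subset\Gm^{\an}=\{|y|=1\}$ or that $\varepsilon=0$. Let $E$ be constructible on $\Omega\times T$, with dual $E^\vee$, and let ${\rm pr}$ be the projection to $T$. Then, for large $N$,
\[
R{\rm pr}_!(E\otimes\K_N)=0,\qquad R{\rm pr}_*(E^\vee\otimes\K_N)=0 .
\]
\end{lm}

\begin{proof}
Let $U_r$ be the open disc of radius $r$ around $1$, a group under multiplication. For small $r$ it acts on $\Omega$. Let $m,p_1\colon\Omega\times T\times U_r\to\Omega\times T$ be the action and the projection. By Lemma \ref{lmfacts}.3, we have $m^*E\cong p_1^*E$ for small $r$. This invariance is all we use about $E$.

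We show that $Rp_{1!}m^*\K_N=0$ for large $N$. By overconvergence, it suffices to look at points of rank one. If $\varepsilon=0$, the stalks at $0$ and $\infty$ vanish, and homogeneity reduces the other stalks to the case $|y|=1$.

The map $Q$ sends a disc of radius $s<1$ in the unit disc onto a disc of radius at most $\max(s^p,|p|^{1/2}s)$. It has degree $p$ on that disc if $s^{p-1}>|p|^{1/2}$. So the inverse image of $yU_r$ under $Q^N$ is a union of discs whose radii tend to $1$, uniformly in $y$ and $\varepsilon$. For large $N$, the map $Q$ therefore induces a bijection between the discs of level $N$ and those of level $N-1$. Hence $R\Gamma_c(yU_r,\K_N)=0$.

Now push $m^*(E\otimes\K_N)$ forward to $T$. Through $p_1$ we get zero. Through $m$ we get $R{\rm pr}_!(E\otimes\K_N)(-1)[-2]$. For the second equality, argue in the same way with closed discs and $Rp_{1*}$.
\end{proof}

We apply this to a complex $E$ of one of the following two kinds.

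(a) $E=Rg_*(\F|_{U^{\an}})$ on $\Gm^{\an}$. Here $U$ is smooth and separated over $S$, and $g$ is a unit with finitely many \emph{critical points}. These are the $c\in U(\OO_{\bar K})$ with $dg(c)\in SS\F_K$.

(b) $E$ is the analytification of a constructible complex on $\bP^1_K$ that is locally constant outside a finite set of units. We call these units the critical values.

In case (a), $E$ is the dual of a constructible complex on each quasi-compact open subset avoiding the critical values. Huber's finiteness theorem \cite[Theorem 2.1]{H2}, applied to the dual of $\F$, shows that $E$ is locally constant on a punctured neighborhood of each critical value. It is Kummer there by \cite[Theorem 2.2]{Lu}.

In both cases put $m_y=\drop_yE$. In case (a), $Rg_*$ commutes with base change and with nearby cycles. So the Milnor formula over $K$ gives
\begin{equation}\label{eqmy}
m_y=-\sum_{g(c)=y}(CC\F_K,dg)_c .
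\end{equation}
The signs are those of \cite{S1}.

\begin{pr}\label{prSP}
Let $E$ be as in {\rm (a)} or {\rm (b)}. Assume that $\delta(y)\ge0$ for each critical value $y\in\bar K$. Put $M_\varepsilon=R\Gamma(E\otimes\K_N(-,\varepsilon))$, the cohomology being geometric.

{\rm 1.} For large $N$, we have
\[
\chi M_0=-r_N\sum_ym_y,\qquad \chi M_0+\Sw M_0=-r_N\sum_ym_y(\kappa_N+\delta(y)).
\]

{\rm 2.} The drop of $\chi M$ at a point $\varepsilon$ is $-\sum_ym_y(r_N-\dim\K_N(y,\varepsilon))$. Consequently $\sum_z\drop_zM=-r_N\kappa_N\sum_ym_y$ on $\Y$.
\end{pr}

\begin{proof}
1. We may enlarge $\Lambda$. We claim that there is a finite extension $K'$, independent of $N$, with two properties. Over $K'$, the complex $M_0$ is a successive extension of shifts of summands of the $\K_N(y,0)$. Its class is $-\sum m_y[\K_N(y,0)]$.

The claim implies the assertion. Indeed, take $s$ with $G_K^s\subset G_{K'}$. By Lemma \ref{lmK}.1, none of these representations has $G_K^s$-invariants. So their Swan conductors are determined by their restrictions to $G_K^s$, and Lemma \ref{lmK}.1 computes them.

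By Lemma \ref{lmvan}, $M_0$ is the sum of the compactly supported cohomologies of fixed small open discs around the critical values $y$. Write the coordinate on such a disc as $y(1+p^Ns)$. Over a fixed finite extension, $E$ is a successive extension of shifts of two kinds of sheaves: copies of $\Lambda$ supported at $y$, and Kummer sheaves $\phi(s)$ of rank one extended by zero. The first kind contributes $\K_N(y,0)$. It remains to show that the second kind contributes $-[\K_N(y,0)]$.

Choose $R$, independently of $N$, so large that $\phi(s)$ is invariant under $U_{|p^N|}$ on the region $|s|\ge R$. The sheaf $\K_N(-,0)$ has no cohomology on the orbits of this group. So that region contributes nothing, by the proof of Lemma \ref{lmvan}.

On $|s|\le R$ and for a fixed large $j$, we have $1+p^Ns=f_N^{p^{N-j}}$, where $f_N$ tends to $\exp(p^js)$. The $\mu_{p^j}$-torsor of $p^j$-th roots of $f_N$ is thus independent of $N$ for large $N$. Let $L_\psi$ be the sheaf that it defines for a character $\psi$. On this disc,
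\[
\K_N(-,0)=\bigoplus_\psi\K_N(y,0)_\psi\otimes L_\psi ,
\]
where $\psi$ runs over the faithful characters and the index denotes the isotypic part.

The finitely many complexes $R\Gamma_c(0<|s|<R,\phi\otimes L_\psi)$ do not depend on $N$. Each has Euler characteristic $-1$. To see this, extend $\psi$ to $\mu_{p^N}$. The same localization identifies the complex with the compactly supported cohomology of an algebraic sheaf of rank one on $\bP^1-\{0,y,\infty\}$. Finally choose $K'$ so that $G_{K'}$ acts trivially on the cohomology of these complexes. The claim follows.

2. Let $\varepsilon'$ be close to $\varepsilon$. The sheaves $\K_N(-,\varepsilon)$ and $\K_N(-,\varepsilon')$ are isomorphic outside small discs around the branch values $y$ of the former. On such a disc, our sheaves are Kummer near the boundary and so extend to $\bA^1_{\bar K}$. Hence the Euler characteristic of the disc is the rank minus the sum of the drops.

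Let $d=r_N-\dim\K_N(y,\varepsilon)$. The drops of the tensor product add up to $m_yr_N+d\rk E$ for $\varepsilon'$. For $\varepsilon$, they add up to $m_yd$ less. This proves the first assertion, and the second follows from Lemma \ref{lmK}.2.
\end{proof}

\subsection{Liouville cycle}\label{ssL}

Let $X$ be smooth over $S$, of dimension $n$. Let $\rho\colon FT^*X\to F^*T^*X_k\to T^*X_k$ be the quotient by $w(\pi)$ followed by the projection. It is flat. For an $(n-1)$-cycle $Z$ on $T^*X_k$, put $\rho^!Z=p^{1-n}\rho^*Z$. Since $\rho\circ w(g)=dg\circ F$, we have
\begin{equation}\label{eqrho}
(\rho^!Z,w(g))_x=(Z,dg)_x .
\end{equation}

Let $\Sigma\subset T^*(X/S)$ be the closure of $SS\F_K$. In characteristic $0$, the singular support is a union of conormal varieties. So the Liouville form $\alpha\in\Omega^1_{T^*(X/S)/S}$ vanishes on the smooth locus of $\Sigma_K$. By \cite{Ep}, there is a finite extension $K'$ such that the normalization $\tilde\Sigma$ of $\Sigma\otimes\OO_{K'}$ has reduced closed fiber.

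\begin{df}\label{dfD}
Let $\Xi$ be an irreducible component of $\tilde\Sigma_k$. Let $c_\Xi$ be the coefficient in $CC\F_K$ of the component specializing to it. Let $\delta_\Xi$ be the order of the annihilator of $\alpha$ in $\Omega^1_{\tilde\Sigma/S}$ at the generic point of $\Xi$. We define $\Delta\F$ as the direct image of $\sum c_\Xi\delta_\Xi[\Xi]$ in $T^*X_k$.
\end{df}

This conical $(n-1)$-cycle does not change when $K'$ is enlarged. It is a linear function of $CC\F_K$. For example, let $\F$ be the constant sheaf on $\Spec\OO_L\subset\bA^1_S$. Then $\Delta\F$ is a fiber, with multiplicity the order of the discriminant of $L/K$.

\begin{pr}\label{prH}
There is a cone $H\subset\rho^{-1}(\Sigma_k)$ of dimension $<n$ with the following property. Let $g$ be a unit on an \'etale neighborhood of a closed point $x\in X_k$. Assume that $w(g)(x)\notin H$ and that $dg$ meets $\Sigma_k$ at no other point near $x$. Then $\delta(g(c))\ge0$ for all critical points $c$ specializing to $x$, and
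\[
\sum_c(CC\F_K,dg)_c\,\delta(g(c))=(\Delta\F,dg)_x .
\]
For the pull-back of $\F$ to $X\times\bA^1$, the pull-back of $H$ has the same property.
\end{pr}

\begin{proof}
Call the covector $w(g)(x)$ \emph{bad} if there are a critical point $c$, a point $\tilde c\in\tilde\Sigma(\OO_{\bar K})$ above $dg(c)$ and a component $\Xi$ containing its reduction, for which the equality $\delta(g(c))=\delta_\Xi$ fails. At a covector that is not bad, the formula follows from conservation of number on $\tilde\Sigma$. Multiplying $g$ by Teichm\"uller lifts shows that the bad covectors form a conical set. We show that they lie in a closed subset of dimension $<n$, and we let $H$ be the largest cone in that subset.

The map $\rho$ has fibers of dimension $1$. So we may discard nowhere dense closed subsets of $\tilde\Sigma_k$, and assume that $\tilde\Sigma$ is affine and \'etale over $\OO_{K'}[y_1,\dots,y_{n-1}]$, with irreducible closed fiber $\Xi$.

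Write $\OO_{K'}=\OO_K[\Pi]/(E)$ with $E$ Eisenstein and with root $\pi'$. Write $\tilde\Sigma=\Spec R/(E)$ with $R$ \'etale over $\OO_K[\Pi,y]$. Lift $\tilde\Sigma\to T^*(X/S)$ to $R/(E^2)$. Since $\alpha$ vanishes in $\Omega^1_{\tilde\Sigma/\OO_{K'}}$, its pull-back is congruent to $b\,d\Pi$ modulo $E$, for a function $b$ on $\tilde\Sigma$. After shrinking, $b$ is zero or a unit times a power of $\pi'$. Then
\[
\delta_\Xi=\max\bigl(0,-\ord(b\,\eta(\pi'))\bigr).
\]

The point $\tilde c$ has two lifts to $R$ with values in $W(\OO^\flat)[1/p]/\xi^2$. One is the canonical lift. The other, $c'$, has Teichm\"uller coordinates and is integral. The differential of $g$ at $\tilde c$ is $\alpha=b\,d\Pi$. So Taylor's formula gives
\[
\eta(g(c))=b(\tilde c)\,\eta(\pi')+\frac{g(c')-[g(c)^\flat]}\xi .
\]
The second term is integral. So no covector is bad if $\delta_\Xi>0$.

Suppose that $\delta_\Xi=0$. The image of $c'$ in $X(\OO_K/\pi^2)$ depends only on the reduction of $\tilde c$, and it does so algebraically on the perfection of $\Xi$. This image defines a linear form $FT^*_xX\to FT^*S=k\,w(\pi)$. The $p$-th power of the reduction of the second term is the value of this form at $w(g)$. So on the line above each point of $\Xi$ at most one covector is bad. The bad covectors lie on the image of a section over the perfection of $\Xi$, which has dimension $n-1$.

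The whole construction is compatible with the product by $\bA^1$.
\end{proof}

If $\F_K$ is locally constant, then $\rho^{-1}(\Sigma_k)$ lies in the line spanned by $w(\pi)$, and we can take $H$ inside the $0$-section.

\section{Characteristic cycle}

We define Milnor numbers in Section \ref{ssM} and prove that they are conserved in families. Section \ref{ssCC} deduces the Milnor formula, and Section \ref{ssP} gives properties of the resulting cycle.

Unless stated otherwise, $X$ is smooth over $S$ of dimension $n$. We put
\[
C=SS\F\cup\rho^{-1}(\Sigma_k),
\]
a cone of dimension $\le n$, and we fix $H\subset C$ as in Proposition \ref{prH}.

\subsection{Milnor numbers}\label{ssM}

\begin{df}\label{dfmu}
A \emph{test} $(g,x)$ is a unit $g$ on an \'etale neighborhood of a closed point $x\in X_k$ satisfying two conditions:

{\rm (1)} The section $w(g)$ meets $C$ at no point near $x$ other than $x$.

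{\rm (2)} $w(g)(x)\notin H$.

\noindent
Its \emph{Milnor number} of level $N$ is
\[
\mu_N(\F,g,x)=\frac1{r_N}\,\chi\bigl(\Phi(\F\otimes g^*\K_N)_x\bigr),
\]
the vanishing cycles being taken on $X\times_S\Spec A$.
\end{df}

The stalk is finite for large $N$, by the proof of the next proposition. Where $w(g)\ne0$, the covering $u^{p^j}=g$ is regular and the kernel on $FT^*X$ is spanned by $w(g)$. So Proposition \ref{prT} gives
\begin{equation}\label{eqsupp}
\Phi(\F\otimes g^*\K_N)_x=0\qquad\text{if }w(g)(x)\notin SS\F .
\end{equation}

Let $X$ be affine, let $(g,x)$ be a test on $X$ with $w(g)(x)\in C$, and let $h_1,\dots,h_m$ be functions. For $t\in k^m$, put $g_t=g+\sum[t_i]h_i$. Consider the covering of $X\times\bA^{1+m}$ defined by
\[
v^p+t_0v=g+\sum t_ih_i .
\]
On its closed fiber we have the section $\omega=w(g_t)+P(v^p,t_0v)w(p)$ of the pull-back of $FT^*X$. On the member with parameters $([t_0],[t])$, it equals $w(g_t)$ if $t_0=0$. If $t_0\ne0$, that member is \'etale over $X$ near its closed fiber, and $\omega=t_0^pw(v)$.

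By Zariski's main theorem, we can choose an affine \'etale neighborhood $B$ of the origin of $\bA^{1+m}_S$, with $B_k$ connected, and an open neighborhood of $(x,0)$ in $X\times B$ with the following properties. Let $Y$ be the covering over this neighborhood. Then $g+\sum t_ih_i$ is invertible on $Y$. The set $Z=\omega^{-1}(C)\subset Y_k$ is finite over $B_k$, with a single point over the origin. The section $\omega$ avoids $H$.

\begin{pr}\label{prflat}
Let $b\in B(k)$ have coordinates $(t_0,t)$. For large $N$, we have
\[
\mu_N(\F,g,x)=
\begin{cases}
\ \sum_{x'\in Z_b}\mu_N(\F,g_t,x')&\text{if }t_0=0,\\[2pt]
\ \frac1p\sum_{x'\in Z_b}\mu_{N-1}(\F,v,x')&\text{if }t_0\ne0.
\end{cases}
\]
The same equalities hold for the intersection numbers of $w(g)$, $w(g_t)$ and $w(v)$ with any $n$-cycle supported on $C$.
\end{pr}

\begin{proof}
The last assertion is conservation of number for $\omega$ \cite[\S10.2]{Fu}, since the covering is finite flat of degree $p$.

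Let $D$ be the perfection of the open subset $|t_0|\ge|\varpi|$ of the rigid generic fiber of $B_k\otimes V$. It is quasi-compact and connected. Teichm\"uller coordinates and $\varepsilon=[\varpi]$ map $\Y_D$ to $B\times\bA^1$. Pulling back $Y\times\bA^1$ and the complex $\E=\F\otimes v^*\K_{N-1}$, we obtain morphisms
\[
Y_D\xrightarrow{\ q\ }\Y_D\xrightarrow{\ f\ }D .
\]
Where $\theta<1$, we have $|t_0|\ge|\varepsilon|>|p|$, so all the coverings involved are \'etale over $X^\diamond\times D$. By Lemma \ref{lmULA}, $\E$ is ULA over $D$ there. Hence, for rational $\theta<1$, the complex
\[
P_\theta=Rf_!\bigl(Rq_!\E|_{[0,\theta]}\bigr)
\]
is constructible. We will correct its Euler characteristic by a boundary term so that it becomes constant.

We first study $Y'=Y-Z$, with projection $q'$. On $Y'_k$ the differential $dg_t$ avoids $\Sigma_k$. So $\F$ is ULA for the map $Y'^{\an}\to\Gm^{\an}\times B^{\an}$ given by $v$. By Lemma \ref{lmvan}, both $Rq'_!\E$ and $Rq'_*\E$ vanish for $1/2\le\theta\le\infty$ when $N$ is large. Their supports are therefore proper over $D$. The direct image on $D$ of the first is constructible, and that of the second is the dual of a constructible complex. The stalks of these direct images at classical points vanish, by Lemma \ref{lmfacts}.4 and Proposition \ref{prT}. So both direct images are zero.

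The set $Z$ is closed in any compactification of $Y$ over $B$. So the boundary of $Y'$ is the disjoint union of $Z$ and the boundary of $Y$. Hence the cone of $Rq_!\E\to Rq_*\E$ is a summand of the cone of $Rq'_!\E\to Rq'_*\E$. This has two consequences. We may replace $Rq_!$ with $Rq_*$ in the definition of $P_\theta$ for $\theta>1/2$. Also, on $\theta\ge1/2$ the complex $M=Rq_!\E=Rq_*\E$ is overconvergent, and so it is locally constant wherever $\E$ is ULA for $q$. In particular, $M$ is locally constant on $1/2\le\theta<1$.

For a point $d\in D$ of rank one, choose $\theta\in(1/2,1)$ standard for the geometric fiber $M_d$, and put
\[
J(d)=\chi(P_{\theta,d})-\tau_\theta(M_d).
\]
This is independent of $\theta$ by Proposition \ref{prGOS}.1.

We show that $J$ is locally constant. The decomposition into annuli over an interval $I$ around $\theta$, with its coordinates, spreads to an \'etale neighborhood of $d$ in the sense of Berkovich. The degrees defining $\tau_\theta$ are locally constant in $(\gamma,d)$, and $\Gamma$ is compact. So $\tau_\theta(M_d)$ is locally constant.

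An inclusion of concentric closed annuli induces an isomorphism on $R\Gamma_c$. So, on this neighborhood, $P_\theta\to P_{\theta'}$ is an isomorphism for $\theta<\theta'$ in $I$. Thus $P_\theta$ is the compactly supported direct image of the overconvergent complex $Rq_*\E$ from a partially proper region $[0,\theta')$. It is then overconvergent as well as constructible, hence locally constant. Therefore $J$ is constant on $D$.

It remains to evaluate $J$. Given $b$, let $d$ be the classical point with coordinates $(t_0,t)$ if $t_0\ne0$, and $(\varpi,t)$ if $t_0=0$. The fiber at $d$ is the family of Definition \ref{dfmu} for a function $g'$ and a level $N'$. In the first case $(g',N')=(v,N-1)$. In the second $(g',N')=(g_t,N)$, because $Q_*\K_{N-1}=\K_N$.

The complex $M_d$ is the pull-back of the complex $M_\varepsilon$ of Proposition \ref{prSP}. The latter is locally constant outside the finitely many $\varepsilon$ for which a critical value is a branch value. It is Kummer at these points by \cite[Theorem 2.2]{Lu}. Lemma \ref{lmfacts}.4 and Proposition \ref{prGOS}.2 show that the vanishing cycles are finite. Together with Proposition \ref{prSP}, they give
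\begin{align*}
J(d)&=\sum_{x'\in Z_b}\chi\,\Phi(\E)_{x'}+\sum_z\drop_zM_d-\Sw M_{d,\infty}\\
&=r_{N'}\Bigl(\sum_{x'\in Z_b}\mu_{N'}(\F,g',x')+\sum_ym_y(\delta(y)-1)\Bigr).
\end{align*}
Let $Z_0$ be the specialization of $CC\F_K$ to $T^*X_k$. By (\ref{eqmy}), Proposition \ref{prH} and (\ref{eqrho}), the last sum is the intersection number of $w(g')$ with $\rho^!(Z_0-\Delta\F)$. This cycle is supported on $C$, so its intersection numbers satisfy the stated equalities. Since $r_N=pr_{N-1}$, the Milnor numbers satisfy them too.
\end{proof}

\subsection{Milnor formula}\label{ssCC}

\begin{lm}\label{lmtest}
Let $X$ be affine and \'etale over $\bA^{n-1}_S$. Let $C'\subset FT^*X$ be a closed subset of dimension $\le n$, and let $\zeta$ be a covector at a closed point $x$. There is a function $g$, invertible at $x$, such that $w(g)(x)=\zeta$ and $w(g)$ meets $C'$ at no other point near $x$.
\end{lm}

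\begin{proof}
Take coordinates $x_1,\dots,x_{n-1}$ vanishing at $x$, and put $x_0=\pi$. Start with any $g$ that is invertible at $x$ and has $w(g)(x)=\zeta$. Add $\sum_{i\ge0,\,j\ge1}[t_{ij}]x_j^px_i$. This does not change $w(g)(x)$. At every other point near $x$, the map from the parameters to the fiber of $FT^*X$ has fibers of codimension $n$. So the dimension of the incidence variety with $C'$ is at most the number of parameters, and a general choice of $t$ works.
\end{proof}

In particular, an $n$-cycle is determined by its intersection numbers with tests. This remains true if the tests must avoid a given closed subset of dimension $<n$, and must meet a given closed subset of dimension $\le n$ in an isolated point.

\begin{thm}\label{thmM}
Let $X$ be smooth over $S$ of dimension $n$, and let $\F$ be a constructible complex on $X$. There is a unique $n$-cycle $CC\F$ with rational coefficients, supported on $SS\F$, such that for every test $(g,x)$ we have
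\[
\mu_N(\F,g,x)=(CC\F,w(g))_x\qquad\text{for all large }N.
\]
It is additive in distinguished triangles and commutes with \'etale pull-back.
\end{thm}

\begin{proof}
Let $\mathcal Q$ be the vector space of sequences of rational numbers modulo those that are eventually zero. A test defines $\mu(g,x)=(\mu_N(\F,g,x))_N\in\mathcal Q$. We first construct a cycle on $C$ with coefficients in $\mathcal Q$.

Let $X$ be as in Lemma \ref{lmtest}. Take a family $g_t$, $t\in\bA^m_k$, in which $\pi$ and the coordinates occur among the $h_i$. Record $w(g_t)(x)$ together with the remaining $m-n$ parameters. This defines a map
\[
X_k\times\bA^m\to FT^*X\times\bA^{m-n},
\]
which is triangular with $p$-th powers on the diagonal. So it is a universal homeomorphism. Hence the inverse image $Z_a$ of a component $C_a$ of $C$ is irreducible, of dimension $m-n+\dim C_a$.

Suppose that $Z_a$ dominates $\bA^m$, so that $\dim C_a=n$. On a dense open subset of $Z_a$, the points define tests and lie on no other component, and the map to $\bA^m$ is a universal homeomorphism followed by an \'etale morphism. By Proposition \ref{prflat}, both $\mu(g_t,x)$ and $(C_a,w(g_t))_x$ are locally constant on this subset. So they are constant. Let $m_a\in\mathcal Q$ be their ratio.

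Compare any test of the family with a general member, using Proposition \ref{prflat} again. We get $\mu(g_t,x)=\sum m_a(C_a,w(g_t))_x$. Any finite set of functions lies in one such family. By Lemma \ref{lmtest}, every component of dimension $n$ is dominant for a large enough family, and $m_a$ does not depend on the family. By the same lemma, the cycles $\sum m_a[C_a]$ are compatible with \'etale maps. So they glue to a cycle that computes $\mu$ for all tests.

Now use the case $t_0\ne0$ of Proposition \ref{prflat}, for the Milnor numbers and for this cycle. It gives $\mu_N(\F,g,x)=\mu_{N-1}(\F,g,x)$ for large $N$. So the $m_a$ are classes of constant sequences, that is, rational numbers. By (\ref{eqsupp}), $m_a=0$ unless $C_a\subset SS\F$. Uniqueness and additivity follow from Lemma \ref{lmtest}.
\end{proof}

\subsection{Properties}\label{ssP}

Let $i\colon X\to P$ be a closed immersion of smooth $S$-schemes. The Milnor number of $i_*\F$ for a function $g$ is that of $\F$ for $g|_X$. So $CC\,i_*\F$ is the inverse image of $CC\F$ under the surjection $FT^*P|_{X_k}\to FT^*X$.

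Now let $X$ be only regular, and embed it locally in a smooth $P$. By \cite[Proposition 3.1.3.2]{S2}, $SS\,i_*\F$ lies in the inverse image of $SS\F$. This allows the following definition.

\begin{df}
For $X$ regular of dimension $n$, we define $CC\F$ as the $n$-cycle supported on $SS\F$ whose inverse image in $FT^*P|_{X_k}$ is $CC\,i_*\F$.
\end{df}

It does not depend on the embedding. Indeed, the diagonal embedding in a product of two affine spaces factors locally through a section of each projection.

We return to a smooth $X$. Let $i\colon W\to X$ be a smooth divisor. We call it \emph{general} if it is $C$-transversal, $\dim C|_W<n$ and $\dim H|_W<n-1$. For an $n$-cycle $Z$ on $C$, let $i^!Z$ be $-p$ times the direct image in $FT^*W$ of the restriction of $Z$ to $FT^*X|_{W_k}$.

\begin{pr}\label{prW}
{\rm 1.} For the projection ${\rm pr}\colon X\times\bA^1\to X$, we have $CC\,{\rm pr}^*\F=-\frac1p\,CC\F\times\bA^1$.

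{\rm 2.} For a general smooth divisor, we have $CC\,i^*\F=i^!CC\F$ and $\rho^!\Delta i^*\F=i^!\rho^!\Delta\F$.
\end{pr}

\begin{proof}
Let $\E=\F\boxtimes\K_N$ on $X\times\Gm$, with coordinate $y$ on $\Gm$. We have $\Phi(\E)=0$ by Proposition \ref{prT}. The restriction of $\E$ to the graph $y=g$ is $\F\otimes g^*\K_N$. Let $\lambda$ be the coordinate on $\bA^1$.

1. The cycle $CC\,{\rm pr}^*\F$ is supported on $C\times\bA^1$. If $(g,x)$ is a test, so is $(g+\lambda^\ell,(x,0))$. Its complex is the pull-back of $\E$ to the covering $\lambda^\ell=y-g$. Since $\Lambda$ has characteristic $\ell$, the direct image of $\Lambda$ from this covering is a successive extension of $\Lambda$ and of $\ell-1$ copies of the extension by zero of $\Lambda$ from $y\ne g$. So the Milnor number is multiplied by $-(\ell-1)$. As $w(\lambda^\ell)=\ell\lambda^{p(\ell-1)}w(\lambda)$, intersection numbers are multiplied by $p(\ell-1)$.

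2. Let $f$ be a local equation of $W$. Take a test $(g,x)$ on $W$ that avoids the image of $H$ and meets the image of $C$ in an isolated point. Extend $g$ to $X$. Then $g+\lambda f$ is a test at every point $(x,\lambda)$.

Blow up $X\times\Gm$ along $f=y-g=0$. The direct image of the pull-back of $\E$ is the sum of $\E$ and of its restriction to the center, twisted and shifted by $[-2]$. On the chart $y=g+\lambda f$, the pull-back is the complex of the test $g+\lambda f$. At the point $\lambda=\infty$, the coverings $u^{p^j}=y$ are regular and their kernel on $FT^*X$ is spanned by $w(f)$. So $\Phi$ vanishes at that point. Hence
\[
\mu_N(i^*\F,g,x)=\sum_\lambda\mu_N({\rm pr}^*\F,g+\lambda f,(x,\lambda)).
\]
In $w(g+\lambda f)$, the coefficient of $w(\lambda)$ is $f^p$, and the restriction to $f=0$ is $w(g)+\lambda^pw(f)$. Each of these two $p$-th powers multiplies the intersection number by $p$. With 1, the right side becomes $(i^!CC\F,w(g))_x$.

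In the same way, the critical points of $g|_W$ correspond to those of $g+\lambda f$, with the same critical values and the same total multiplicities. The coordinate $\lambda$ of these points is integral because $df(x)\notin\Sigma_k$. We have $\Delta\,{\rm pr}^*\F=-\Delta\F\times\bA^1$. So Proposition \ref{prH} gives the second equality.
\end{proof}

Example. Let $K$ contain $\mu_p$, and let $u$ be a unit on $X$ such that $du$ does not vanish on $X_k$. Let $0<m<e/(p-1)$. Let $\F$ be the extension by zero of a nontrivial sheaf of rank one on $X_K$ trivialized by $v^p=1+u\pi^{pm}$. By \cite[Lemma 3.2.5, Proposition 3.2.6]{S2}, $SS\F$ is a line bundle $L$. On a general section, $\dim+\Sw$ equals $pe/(p-1)-pm$. Apply Proposition \ref{prW}.2 $n-1$ times, and then Theorem \ref{thmC} below for $X=S$. We find
\[
CC\F=(-1)^np^{1-n}\Bigl(\frac{pe}{p-1}-pm\Bigr)[L].
\]

We next fix notation for pencils on $\bP=\bP^d_S$. For linear forms $s_0,s_1$, put
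\[
X_1=\{s_0=0\},\qquad X'_1=\{s_1=0\},\qquad X_2=X_1\cap X'_1,\qquad g=s_0/s_1 .
\]
We call the pencil \emph{general} if two conditions hold. First, $X_1$ and $X'_1$ are general in $\bP$, and $X_2$ is general in $X_1$ and $C$-transversal. Second, on $s_0s_1\ne0$ the section $w(g)$ avoids $H$ and meets $C$ in finitely many points.

These conditions hold for a general choice of the coefficients modulo $\pi^2$. Indeed, the projectivization of $C$ has dimension $\le d$, and prescribing a point and a conormal line imposes at least $d+1$ conditions on a hyperplane. For the second condition, fix $s_0$ and count dimensions as in Lemma \ref{lmtest}.

Let $\tilde\bP$ be the blow-up along $X_2$, with $g\colon\tilde\bP\to\bP^1$. Along $X_1$, $X'_1$ and the exceptional divisor, the coverings $u^{p^j}=g$ are regular. Their kernels on $FT^*\bP$ are conormal to $X_1$, $X'_1$ or $X_2$. By Proposition \ref{prT}, $\Phi(\F\otimes g^*\K_N)$ on $\tilde\bP$ is therefore supported at the finitely many points where $s_0s_1\neq0$ and $w(g)$ meets $C$.

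We normalize the perverse $t$-structure so that $\Lambda[n]$ is perverse.

\begin{pr}\label{preff}
{\rm 1.} If $X$ is regular and $\F$ is perverse, then $CC\F$ is effective.

{\rm 2.} If $X$ is smooth and $\F_K=0$, then $CC\F=\rho^!CC(\F|_{X_k})$, where the cycle on the right is that of {\rm\cite{S1}}.
\end{pr}

\begin{proof}
Both assertions are local, so we may assume $X=\bP$. Use a Veronese embedding of high degree. By Lemma \ref{lmtest}, a general pencil then meets each $n$-dimensional component of $C$ at a point lying on no other component.

1. Let $x$ be such a point. Put $B=\Spec\OO_K[\varepsilon]$, and let $j\colon Y\to\bP\times\bP^1\times B$ be the hypersurface $s_1Q^N(u)=s_0$. It suffices to show that $\Phi(\F|_Y)$ is concentrated in degree $0$ at the point above $x$.

For the lower bound, return to the proof of Proposition \ref{prT}. Let $m$ be the relative dimension of one of the rings $R_j$. Restriction to a principal divisor lowers perverse degrees by at most one. So both sides of (\ref{eqZ}) lie in ${}^pD^{\ge m}$, and the left side lies in ${}^pD^{\ge m+1}$. The local cohomology of their cone along $\pi=0$ thus lies in ${}^pD^{\ge m}$. Near $x$, its support is quasi-finite over the locus $\pi=\varpi=0$ of $\Spec R_j$, which has dimension $m-1$. So its stalks lie in degrees $\ge1$. The left side of (\ref{eqZ}) dies in the limit as before. Hence $\Phi$ lies in degrees $\ge0$.

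For the upper bound, note that $Y\to\bP$ is smooth near our point, so that $Rj^!\F=\F(-1)[-2]$ there. Let $\G$ be the direct image on $B$ of $\F[2]$ from the complement of $Y$. This complement is affine, so $\G\in{}^pD^{\le0}$ by Gabber's theorem \cite[XV]{ILO}. The complex $\G$ is locally constant at the point $\varepsilon=0$ of $B_K$, because the pencil is general. Since $\Phi$ kills complexes coming from $S$, our stalk is a summand of $\Phi(\G)[-1]$.

We must therefore show that $\Phi(\G)$ lies in degrees $\le-1$. We may replace $\G$ with $L[s]$, where $L$ is a locally constant sheaf on a stratum of dimension $s$, extended by zero. The point $\varepsilon=0$ of $B_K$ lies in the open stratum. The case $s=0$ is clear. For $s=1$, the stratum meets $\bar\Y$ in finitely many points with algebraically closed residue fields, and the bound follows from Lemma \ref{lmfacts}.4.

For $s=2$, we need $H^2(\bar\Y,L)=0$, that is, the surjectivity of $H^1(K,L_\infty)\to H^2_c(\Y,L)$. By Poincar\'e duality on the rigid curve of Section \ref{ssE}, the target is a quotient of $H^2_c(\Y_{(\theta,\infty)},L)$ for large $\theta$. By right exactness, we are reduced to the constant sheaf over a finite extension of $K$. In that case the surjectivity follows from $\Phi(\Lambda)=0$.

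2. We may assume that each fiber of $g$ contains at most one characteristic point \cite[\S4]{Be}. Taking the direct image by $g$, we are reduced to a complex $\G$ on $\bP^1_k$. Here $\Phi$ is the usual functor of vanishing cycles over $V$. Over $\bC$, the polynomial $Q^N$ is additive. After enlarging $\Lambda$, the sheaf $\K_N$ is a sum of $r_N$ Artin--Schreier sheaves $\mathcal L(cy)$ with $|c|>1$. By the rank formula for the local Fourier transform \cite[2.4.3]{La}, each of them contributes minus the total dimension of the vanishing cycles of $\G$. So Theorem \ref{thmM} becomes the Milnor formula of \cite{S1}.
\end{proof}

\section{Conductor formula}

We apply Proposition \ref{prGOS}.3 to the coverings $Q^N$ of the base of a pencil. Their conductor over $\OO_K$ is known from Section \ref{ssSP}. Section \ref{ssRH} computes the conductor over $W(\bC)$, and Section \ref{ssC} compares the two.

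\subsection{Coverings of the projective line}\label{ssRH}

Let $\G$ be a constructible complex on $\bP^1_S$. Let $T$ be the closure of the finite set where $\G_K$ is not locally constant. Call a finite flat covering $\phi\colon Y\to\bP^1_S$ \emph{good} if $Y$ is smooth over $S$ and $\phi$ is $SS\G$-transversal and \'etale over $T$. Call a section of $\bP^1_S$ \emph{good} if it is $SS\G$-transversal and disjoint from $T$.

\begin{pr}\label{prRH}
The number $a_0=a(S,s^*\G)$ is the same for all good sections $s$. For a good covering $\phi\colon\bP^1_S\to\bP^1_S$ of degree $m$, we have
\[
a(\bP^1,\phi^*\G)=m\,a(\bP^1,\G)-(2m-2)a_0 .
\]
\end{pr}

\begin{proof}
Consider a family of sections, or of smooth coverings, over an open subset of $\bA^1_S$ with coordinate $t$. Suppose that the member at $t=[b]$ is good, where $b\in k$. Pull the family back to $A$ by $t=[b+\varpi]$. The direct image of $\G$ is locally constant on $\Spec A[1/\pi]$, and it has no vanishing cycles by Proposition \ref{prT}. By Proposition \ref{prGOS}.3, the good member has the same conductor as the member at $[t]$ over $W(k(t)^{\rm perf})$. So all such good members have the same conductor.

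Sections, endomorphisms of degree $m$, and double coverings $v^2+fv=f'$ with forms $f,f'$ of degrees $j,2j$ are each parametrized by an open subset of an affine space. Joining two points by a line, we see that in each of these three families all good members have the same conductor.

Over all but finitely many points, $SS\G$ is a finite union of lines. So a smooth covering with separable closed fiber becomes good after a general translation by $PGL_2(\OO_K)$.

Put $b(\phi)=a(Y,\phi^*\G)-\deg\phi\cdot a(\bP^1,\G)$. Apply the Grothendieck--Ogg--Shafarevich formula on $\bP^1_k$ to the restriction of $\G\otimes\phi_*\Lambda$ and to the slope components of its nearby cycles. It expresses $b(\phi)$ as a sum over the branch points in $\bP^1_k$. Each term depends only on the \'etale germ of $\phi_*\Lambda$, up to constant summands. Let $b_m$ be the value of $b$ for good endomorphisms of degree $m$.

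Choose a good $\phi$ of degree $m\ge2$ whose reduction is a Lefschetz pencil \cite[XVII]{SGA7}. At each branch point, it is the disjoint union of a double covering and of trivial sheets. Its discriminant double covering has the same germs. So this double covering is good, has $j=m-1$ and has $b=b_m$.

On the other hand, take $m-1$ good endomorphisms of degree $2$ with disjoint branch loci. The product of their quadratic characters defines a good double covering with $j=m-1$ and $b=(m-1)b_2$. Hence $b_m=(m-1)b_2$.

Finally take $\phi(u)=u^\ell$, in a coordinate for which $0$ and $\infty$ are good sections. The sheaf $\phi_*\Lambda$ is a successive extension of $\Lambda$ and of $\ell-1$ copies of the extension by zero of $\Lambda$ from $\Gm$. So $b_\ell=-2(\ell-1)a_0$, and $b_2=-2a_0$.
\end{proof}

\subsection{Conductor formula}\label{ssC}

We write $(Z,0)$ for the degree of the intersection of a cycle $Z$ with the $0$-section.

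\begin{thm}\label{thmC}
Let $X$ be a regular scheme with a closed immersion $i\colon X\to\bP=\bP^d_S$. For every constructible complex $\F$ on $X$, we have
\[
a(X,\F)=(\Delta i_*\F,0)_{T^*\bP_k}-(CC\F,0)_{FT^*X}.
\]
\end{thm}

\begin{proof}
We have $(CC\,i_*\F,0)=(CC\F,0)$, so we may assume $X=\bP$. Put $Z=CC\F-\rho^!\Delta\F$. As in (\ref{eqrho}), $\rho^!$ preserves the intersection number with the $0$-section. So we must prove $a(\bP,\F)=-(Z,0)$. We use induction on $d$.

Take a general pencil. For $d=0$, this means that $g$ is a general unit of $\OO_K$ and that $X_1,X_2$ are empty. Let $Z_1,Z_2$ be the cycles defined like $Z$ for the restrictions of $\F$ to $X_1,X_2$. By Proposition \ref{prW}.2, they are obtained from $Z$ by applying $i^!$ once and twice.

Let $\G=Rg_*(\F|_{\tilde\bP})$. The sections $0$ and $\infty$ are good for $\G$, by \cite[Proposition 3.1.3]{S2} and the choice of the pencil. We have
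\[
a(\bP^1,\G)=a(\bP,\F)+a(X_2,\F),\qquad a_0=a(X_1,\F).
\]
The singular points of $\G_K$ are critical values of $g$. They are units and satisfy $\delta\ge0$, and their drops $m_y$ are given by (\ref{eqmy}).

Let $M$ be the direct image of $\G\otimes\K_N$ on $\Spec A$, with $N$ large. By Theorem \ref{thmM},
\[
\chi\,\Phi(M)=r_N\,(CC\F,w(g)),
\]
where the intersection number is summed over $s_0s_1\ne0$. The closed stalk of $M$ is zero. So Proposition \ref{prSP} and Proposition \ref{prH} give
\[
a(M|_{\OO_K})-\sum_z\drop_zM=-r_N\sum_ym_y\delta(y)=r_N\,(\rho^!\Delta\F,w(g)).
\]
For $\varepsilon=1$, the covering $Q^j$ is good. Indeed, it is \'etale over $\bA^1_k$, and its kernel at $\infty$ is conormal to the section $\infty$. By the first paragraph of the proof of Proposition \ref{prRH}, its conductor equals the one over $W(\bC)$. So that proposition gives
\[
a(M|_{W(\bC)})=r_N\bigl(a(\bP^1,\G)-2a_0\bigr).
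\]
Substituting these three equalities in Proposition \ref{prGOS}.3, we obtain
\begin{equation}\label{eqpen}
a(\bP,\F)-2a(X_1,\F)+a(X_2,\F)=-(Z,w(g)).
\end{equation}

It remains to show that
\begin{equation}\label{eqch}
(Z,0)-2(Z_1,0)+(Z_2,0)=(Z,w(g)).
\end{equation}
The line spanned by $w(g)$ extends to a morphism from $\tilde\bP_k$ to the projective bundle of $FT^*\bP$. So each of the four terms is the degree of a fixed class on the projectivization of $Z$. The rational Chow group of $d$-cycles of this bundle has rank $d+1$. It is spanned by the projectivizations of the cycles $(-1)^j\rho^![T^*_L\bP_k]$, for general linear subspaces $L$ of dimensions $j=0,\dots,d$.

For such a cycle, the left side of (\ref{eqch}) is $\chi(L)-2\chi(L\cap X_1)+\chi(L\cap X_2)$. This is $1$ for $j=0$ and $0$ otherwise. The right side counts the critical points of $g$ on $L$ and has the same value. This proves (\ref{eqch}). The theorem follows from (\ref{eqpen}), (\ref{eqch}) and the induction hypothesis.
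\end{proof}

\begin{cor}
Let $X$ be regular and projective over $S$. Let $\F$ and $\F'$ be constructible complexes whose stalks have the same Euler characteristic at every point of $X_K$. Then
\[
a(X,\F)-a(X,\F')=-(CC\F-CC\F',0)_{FT^*X}.
\]
\end{cor}

\begin{proof}
In characteristic $0$, the characteristic cycle depends only on the Euler characteristics of the stalks. So $\Delta i_*\F=\Delta i_*\F'$.
\end{proof}

\end{document}
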